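\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Generalized boundary rigidity without analyticity or ampleness}
\author{Claude}
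\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g^\circ)$ be any smooth compact Riemannian manifold with boundary, of dimension between $3$ and $7$. We prove that the areas of finitely many finite dimensional families of immersed minimal hypersurfaces determine every metric near $g^\circ$ up to a diffeomorphism, with a Lipschitz estimate in Sobolev norms. In higher dimensions the same holds if every point lies on a minimal hypersurface with boundary outside $M$, or if $M$ carries a suitable convex function. This removes the analyticity and conformality assumptions from a theorem of Busch, Liimatainen, Salo and Tzou, and in dimensions at most $7$ also their ampleness assumption.

The main tool is the gluing of catenoidal necks. One neck identifies the kernel of the minimal surface transform on $2$-tensors. Many necks, together with the Weyl law for the volume spectrum, show that ampleness is automatic.
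\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of a metric on a compact manifold $M$ of dimension $n+1\ge3$ from the areas of the minimal hypersurfaces that cross it. Busch, Liimatainen, Salo and Tzou \cite{BLST} proved local uniqueness and H\"older stability for this \emph{generalized boundary rigidity problem} under three restrictions. The background metric is real-analytic, the unknown metrics are conformal to it, and there is a minimal hypersurface tangent to every hyperplane. We show that, once immersed hypersurfaces are admitted, the first two restrictions can be dropped in all dimensions, and the third for $n\le6$.

A \emph{surface} will mean a two-sided immersion $\iota$ of a compact connected $n$-manifold $\Sigma$ with nonempty boundary. We write $\nu$ for a unit normal and $A=\nabla\nu$ for the second fundamental form. On a minimal surface, the linearized minimal surface equation is
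\[
Jv:=\Delta_\Sigma v+\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)v=0.
\]
Its solutions are the Jacobi fields. The surface is \emph{admissible} if $0$ is not a Dirichlet eigenvalue of $J$.

\subsection{Determining the full metric from areas of minimal surfaces}

Let $(\tM,g^\circ)$ be a smooth compact connected Riemannian manifold of dimension $n+1$. Let $M\ne\tM$ be a compact domain with smooth boundary in its interior.

\begin{Definition}
A surface in the interior of $\tM$ is \emph{anchored} if its boundary lies in $\tM\setminus M$. We call $(M,g^\circ)$ \emph{ample} if every hyperplane in $T_yM$, $y\in M$, is tangent to an anchored minimal surface.
\end{Definition}

This is the immersed version of \cite[Definition 1.1]{BLST}, and the measurements are defined as in that paper. Take an admissible anchored minimal surface $\Sigma$ for $g^\circ$, and pull metrics back to $\Sigma\times[-t_0,t_0]$ by its normal exponential map. For $g$ near $g^\circ$ and small $f\in C^\infty(\p\Sigma)$, there is a unique small $g$-minimal graph with boundary value $f$. Its $g$-area is denoted by $F_\Sigma(g)(f)$.

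\begin{Theorem}[Informal version of Theorem \ref{thm:stability}]\label{thm:main}
Let $2\le n\le6$ and let $g^\circ$ be any smooth metric. There are anchored minimal surfaces $\Sigma_1,\dots,\Sigma_N$ and finite dimensional balls $B_j$ of boundary values with the following property. If $g_1,g_2$ are smooth metrics close to $g^\circ$ that agree outside $M$, then
\[
\norm{\Psi^*g_2-g_1}_{L^2(M)}\le C\sum_{j=1}^N\norm{F_{\Sigma_j}(g_1)-F_{\Sigma_j}(g_2)}_{H^{n/2+1}(B_j)}
\]
for some diffeomorphism $\Psi$ equal to the identity outside $M$. The same holds for $n\ge7$ under condition (b) or (c) below.
\end{Theorem}

No geometric hypothesis is needed for $n\le6$ because of the next result.

\begin{Theorem}\label{thm:ample}
The manifold $(M,g^\circ)$ is ample in each of the following cases.
\begin{enumerate}
\item[(a)] $2\le n\le6$.
\item[(b)] Some smooth function $\rho$ near $M$ satisfies $\tr_\Pi\nabla^2\rho>0$ for all tangent hyperplanes $\Pi$.
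\item[(c)] Every point of $M$ lies on an anchored minimal surface.
\end{enumerate}
\end{Theorem}

\subsection*{The minimal surface transform on tensors}

The derivative of the area data in the direction of a symmetric $2$-tensor $h$ is given by
\[
\cR h(\Sigma)=\frac12\int_\Sigma\tr_\Sigma h .
\]
We determine its kernel. Here $\cL_X$ denotes the Lie derivative.

\begin{Theorem}\label{thm:kernel}
Let $(M,g^\circ)$ be ample, and let $h$ be smooth on $\tM$ and zero outside $M$. Then $\cR h$ vanishes on all anchored minimal surfaces if and only if $h=\cL_Xg^\circ$ for a smooth vector field $X$ that is zero outside $M$.
\end{Theorem}

\subsection{Motivation}

The problem was posed in \cite{ABN}. It is prompted by the proposal \cite{RT} that entanglement entropies of a boundary theory are areas of minimal surfaces in a bulk space. A basic concern is whether part of the bulk can be hidden from all such surfaces. A closed stable minimal hypersurface is a natural barrier, since area minimizers may never pass it. Theorems \ref{thm:main} and \ref{thm:ample} show that for $n\le6$ nothing is hidden if unstable and immersed surfaces are measured as well.

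\subsection{Novelty of the results}

The closest result is \cite[Theorems 1.2 and 4.2]{BLST}, described above. For three-dimensional balls, Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} prove local conformal rigidity and stability near generic area simple metrics, using a family of optimal dimension. Also in dimension three, uniqueness of the full metric from infinite dimensional data is proved in \cite{ABN} under geometric restrictions. It is proved in \cite{CLLT} for manifolds foliated by minimal surfaces and for certain Einstein metrics. The linearized problem for tensors is studied in \cite{GSUZ}. As noted in \cite{BLST}, ampleness follows from \cite{MR} in dimension three when there are no closed minimal surfaces. To our knowledge, Theorem \ref{thm:main} is the first stability result that applies to every smooth background metric.

Several ingredients come from earlier work. The use of Runge approximation to obtain the Bolker condition is due to \cite{BLST}, and the passage from linear to nonlinear stability follows \cite{SU}. The analysis of one neck follows the pattern of \cite{MPP,FP}. The idea that many necks act as a distributed force comes from the doubling constructions of Kapouleas \cite{Ka}. The method of producing minimal hypersurfaces from the Weyl law is due to \cite{IMN,MNS}, and \cite{So} compares the volume spectrum with stable barriers.

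Our results have limitations. Theorem \ref{thm:main} is local, like the theorem of \cite{BLST}, whereas \cite{CLLT} is global. Our surfaces may have self-intersections, although in the setting of \cite{BLST} they can be taken embedded (Remark \ref{rem:final}). We do not bound the dimensions of the families. Finally, we do not know whether every metric is ample when $n\ge7$. The restriction $n\le6$ enters only through the regularity theory used in Section \ref{sec:points}.

\subsection{Organization}

Section \ref{sec:prelim} collects facts on the area functional and states the gluing lemma. Theorem \ref{thm:ample} is proved in Section \ref{sec:ample}, Theorem \ref{thm:kernel} in Section \ref{sec:kernel}, and the stability theorem in Section \ref{sec:stability}. Appendix \ref{sec:neck} proves the gluing lemma.

\section{Area functional and catenoidal necks}\label{sec:prelim}

We \emph{trim} an anchored surface by passing to the components of a smooth compact subdomain whose interior contains the preimage of $M$. This confines the surface to any given neighborhood of $M$. After extending $\tM$ and the metrics, we may therefore assume that $\tM$ is closed. Until Section \ref{sec:stability} we write $g=g^\circ$.

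\subsection{Graphs and Jacobi fields}

A \emph{sheet} is a surface $\Sigma$, not necessarily minimal, together with a smooth positive density on $\Sigma$ and an immersion $\Phi:\Sigma\times[-t_0,t_0]\to\tM$ extending $\iota$. The graph of $u$ is the map $x\mapsto\Phi(x,u(x))$. Define $\cH(u)$ by requiring that the first variation of its area be $-\int_\Sigma\cH(u)\varphi$ for compactly supported $\varphi$. Then
\begin{equation}\label{eq:div}
\cH(u)=\Div a(x,u,du)+a_0(x,u,du)
\end{equation}
is a quasilinear elliptic operator and a positive multiple of the mean curvature. The linearization $L=D\cH(0)$ is formally self-adjoint. It equals $J$ for a minimal surface in Fermi coordinates with its area density.

The sheet is \emph{admissible} if $L$ has no Dirichlet kernel. By strict domain monotonicity of eigenvalues, this holds after an arbitrarily slight shrinking \cite[Appendix C]{BLST}. For an admissible minimal surface, the implicit function theorem gives minimal graphs depending smoothly on the boundary value and the metric. In particular every Jacobi field is tangent to a family of minimal surfaces. Moreover, $DF_\Sigma(g)h$ is the transform $\cR h$ evaluated on these graphs \cite[Proposition 2.3]{BLST}.

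\begin{Lemma}\label{lem:runge}
On an admissible sheet, the $1$-jets of a solution of $Lv=0$ can be prescribed at finitely many interior points. If $\Sigma$ is minimal and $p$ is an interior point, there is a finite dimensional family $\Sigma_z$ of minimal graphs for which
\begin{equation}\label{eq:jet}
(z,x)\mapsto(\iota_z(x),\nu_z(x),A_z(x))
\end{equation}
is a submersion at $(0,p)$. The target is the manifold of triples $(y,\nu,A)$ with $A$ symmetric and trace-free on $\nu^\perp$.
\end{Lemma}

\begin{proof}
Local solutions realize all $2$-jets compatible with the equation. By Runge approximation, solutions on a union of small disjoint balls can be approximated by global ones. The jets of global solutions thus form a dense subspace of a finite dimensional space, and so fill it. A Jacobi field $v$ moves the point by $v\nu$ and the normal by $-\nabla v$. It changes $A$ by $-\nabla^2v$ plus terms in the $1$-jet of $v$. This gives the second claim.
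\end{proof}

Applying this to a flat disc and rescaling the metric, we also obtain small minimal discs with any prescribed triple $(y,\nu,A)$.

\subsection{One neck}

A \emph{configuration} consists of two admissible sheets $\Sigma_\pm$ and a chart $(x,t)\in\R^n\times\R$ of $\tM$. We require that on a disc $\{|x|\le r_0\}$ in the interior of $\Sigma_\pm$ the density is $dx$ and
\[
\Phi_\pm(x,t)=(x,v_\pm(x)\pm t),\qquad v_\pm(0)=0,\quad dv_\pm(0)=0 .
\]
The configuration is \emph{normalized} if $g(0)$ is Euclidean. We consider only configurations that are $C^\infty$-close to a normalized one, with the same underlying manifolds and discs.

Let $P=a^{jk}\p_j\p_k$ be the common principal part of $L_\pm$ at $x=0$, and let $\Gamma$ be its standard fundamental solution, so that $P\Gamma=\delta_0$. The constant metric $g(0)$ has a catenoid $\cC$ whose part over $|x|\ge r_*$ consists of two graphs $t=\pm\phi_\pm(x)$ with
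\begin{equation}\label{eq:cat}
|\p^\beta(\phi_\pm-\Gamma)|\le C_\beta|x|^{3/2-n-|\beta|},\qquad|\beta|\ge1 .
\end{equation}
Here $r_*$ depends only on $n$. Indeed, in the Euclidean case take $|t|=\phi(|x|)$ with $\phi'(r)=c_n(r^{2n-2}-c_n^2)^{-1/2}$ and $c_n=|S^{n-1}|^{-1}$. In general, apply a linear map close to the identity that preserves $\{t=0\}$ and is conformal from the Euclidean metric to $g(0)$. Its scale is fixed by \eqref{eq:cat}, and it can be chosen smoothly in $g(0)$. The tilt of the axis causes a relative error $O(|x|^{-1}\log|x|)$.

Let $\Sigma_\eps$ be the manifold obtained by removing $\{|x|<r_*\eps\}$ from both sheets and inserting the core of $\eps\cC$. Put $r=|x|$ on the discs, $r=r_0$ on the rest of the sheets, and $r=r_*\eps$ on the core. Fix $\alpha\in(0,1)$. The norm $\norm{u}_{k,\gamma}$ is the supremum over all points of $r^{-\gamma}$ times the $C^{k,\alpha}$ norm of $u$ on a ball of radius comparable to $r$, rescaled to unit size.

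Finally, fix a cutoff $\chi$ equal to $1$ for $|x|\le5/4$ and to $0$ for $|x|\ge7/4$, and write $\chi_\varrho=\chi(\cdot/\varrho)$.

\begin{Lemma}\label{lem:neck}
Each normalized configuration has a neighborhood on which the following holds with uniform constants $c,C>0$. Suppose that $b\in C^{2,\alpha}(\Sigma_+\sqcup\Sigma_-)$, $\Theta\ge1$ and $0<\eps<1/2$ satisfy
\[
\norm b_{2,2}\le\Theta,\qquad\norm b_{2,3/2}\le c,\qquad\kappa:=\Theta\eps^{1/2}|\log\eps|\le c .
\]
Let $c_0$ be either $0$ or $\eps\phi_+(x_0/\eps)$, where $r_*\eps\le|x_0|\le r_0$. Then there is a $C^{2,\alpha}$ immersion of $\Sigma_\eps$ with these properties.
\begin{enumerate}
\item On $\Sigma_\pm\cap\{r\ge2r_*\eps\}$ it is the graph of $b+\psi_\pm$, where $\cH_\pm(b+\psi_\pm)=\cH_\pm(b)$ and
\begin{equation}\label{eq:psi}
\psi_\pm=\chi_{r_0/2}\big(\eps\phi_\pm(x/\eps)\mp c_0\big)+e,\qquad\norm e_{2,3/2}\le C\kappa .
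\end{equation}
\item The remaining part lies within $C\eps|\log\eps|$ of the origin. It is minimal if $\cH_\pm(b)=0$ for $|x|\le2r_*\eps$.
\item If $b=0$ and $c_0=0$, its dilation by $1/\eps$ converges to $\cC$ locally in $C^2$ as $\eps\to0$, uniformly in the configuration.
\item For fixed $\eps,\Theta,x_0$, it depends continuously in $C^2$ on the configuration and on $b\in C^2$.
\end{enumerate}
\end{Lemma}

The proof is in Appendix \ref{sec:neck}. There is no balancing condition, because the boundaries of the sheets are allowed to move.

\section{Existence of sufficiently many minimal surfaces}\label{sec:ample}

Fix a nonempty open set $E\subset\tM$. Let $\Omega$ be the union of all minimal surfaces with boundary in $E$, and put $K=\tM\setminus\Omega$. Small discs show that $E\subset\Omega$, and Lemma \ref{lem:runge} shows that $\Omega$ is open. Each point of $\Omega$ is joined to $E$ by a path in $\Omega$.

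\subsection{From points to hyperplanes}

\begin{Lemma}\label{lem:directions}
Every hyperplane at a point $y\in\Omega$ is tangent to a minimal surface with boundary in $E$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:runge}, there are such surfaces passing through $y'$ and depending smoothly on $y'$ near $y$. Use two copies of the surface through $y'$ as a configuration centered at $y'$. Glue them by Lemma \ref{lem:neck} with $b=0$ and $c_0=0$.

Send $(y',q)$, with $q\in\cC$, to the tangent plane of the glued surface at the point corresponding to $q$. This map into the Grassmann bundle is continuous. As $\eps\to0$ it converges locally uniformly to $(y',q)\mapsto(y',T_q\cC)$. The limit is a local diffeomorphism, and its image contains every hyperplane at $y$ except the horizontal one. By degree theory, each of these is attained for small $\eps$. The horizontal hyperplane is tangent to the original surface.
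\end{proof}

With $E=\tM\setminus M$, this proves Theorem \ref{thm:ample}(c).

\subsection{Removing mean curvature with many necks}

\begin{Proposition}\label{prop:complete}
Let $S$ be a compact connected immersed hypersurface that meets $\Omega$ and whose boundary, possibly empty, lies in $\Omega$. If $S$ is minimal near the preimage of $K$, then $S$ lies in $\Omega$.
\end{Proposition}

\begin{proof}
Suppose that $p\in S$ lies over $K$. We construct a minimal surface through this point with boundary in $E$, which is a contradiction.

\emph{Step 1: preparation.} Pass to a two-sided cover if necessary. If $\p S\ne\emptyset$, join two copies of $S$ by the product of $\p S$ with a small loop in its normal plane. This gives a closed immersed hypersurface. Draw a thin finger from it along a path in $\Omega$ to $E$, and cut off the tip. All changes take place in $\Omega$. We may thus assume that $S$ is an admissible sheet in Fermi coordinates, with boundary in $E$, and that $H=\cH(0)$ is supported over $\Omega$.

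Choose $\zeta\in C_c^\infty(S^{\rm int})$ such that $\supp(1-\zeta)$ lies over $E$. Let $d>0$ be small, and let $\{p_i\}$ be a maximal $10d$-separated subset of $\supp(\zeta H)$. Partition this support into Borel sets $Z_i\subset B(p_i,10d)$, and put
\[
\tau_i=\int_{Z_i}\zeta H=O(d^n),\qquad\eps_i=|\tau_i|^{1/(n-1)}.
\]
No neck is placed at $p_i$ if $\tau_i=0$. Take $\alpha=1/(10n)$ and a small $\delta>0$, and let
\[
\mathcal K=\{v\in C^{2,\alpha}(S):\ \norm v_{C^{1,\alpha}}\le\delta,\ \norm v_{C^{2,\alpha}}\le d^{-2\alpha}\}.
\]
This set is convex and compact in $C^2(S)$. The constants below do not depend on $i,d,\delta$ or $v\in\mathcal K$.

\emph{Step 2: the necks.} Use coordinates $x$ centered at $p_i$ in which the area density is $dx$ and the metric is Euclidean at $0$. We describe the case $\tau_i>0$. If $\tau_i<0$, reverse the sign of $t$.

Let $\ell$ be the first order Taylor polynomial of $v$ at $p_i$. As $\Sigma_+$ take a small disc, of fixed radius, in the graph of $\ell$, and use the chart $(x,t-\ell(x))$. As $\Sigma_-$ take a minimal surface with boundary in $E$ that is tangent to this disc at its center. For $\ell=0$ it exists by Lemma \ref{lem:directions}, and the configuration is normalized. By Lemma \ref{lem:runge} it can be chosen to depend smoothly on small $\ell$, and locally on the base point. Since $\supp(\zeta H)$ is compact, finitely many of the neighborhoods in Lemma \ref{lem:neck} contain all these configurations when $\delta$ is small.

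Apply that lemma with $\eps=\eps_i$, $|x_0|=d$ and $c_0=\eps\phi_+(x_0/\eps)$. Take $b=\chi_{2d}(v-\ell)$ on $\Sigma_+$ and $b=0$ on $\Sigma_-$. The hypotheses hold for small $d$, with $\Theta=Cd^{-2\alpha}$ and $\norm b_{2,3/2}\le Cd^{1/2-2\alpha}$. Write $\psi_i$ for the resulting function $\psi_+$, and put $\psi_i^0=\tau_i(\Gamma-\Gamma(x_0))$.

On the annulus $d\le|x|\le2d$ define
\[
f_i=\cH(v)-\cH(v+\chi_d\psi_i),\qquad f_i^0=-P(\chi_d\psi_i^0).
\]
Both vanish near the boundary of the annulus, and we extend them by zero. Since $P(\chi_d\psi_i^0)=\tau_i\delta_0-f_i^0$ on $\R^n$, we have $\int f_i^0=\tau_i$.

Rescale functions on the annulus by $\psi\mapsto d^{-2}\psi(d\,\cdot)$. Then $\psi^0_i$ is bounded in $C^{2,\alpha}$. By \eqref{eq:cat} and \eqref{eq:psi}, the rescaled norm of $\psi_i-\psi_i^0$ is at most
\[
Cd^{-2\alpha}(\eps_i/d)^{1/2}|\log\eps_i|\le Cd^{3\alpha}.
\]
On the annulus, the $1$-jets of $v$ and $v+\chi_d\psi_i$ differ from each other by $O(d)$. They differ from the $1$-jet of $v$ at $p_i$ by $O(d^{1-2\alpha})$. Hence $f_i+P(\chi_d\psi_i)=O(d^{1-2\alpha})$ in the scale invariant $C^{0,\alpha}$ norm. It follows that
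\begin{equation}\label{eq:fi}
\norm{f_i^0}_{L^\infty}\le C,\qquad\norm{f_i^0}_{C^{0,\alpha}}\le Cd^{-\alpha},\qquad\norm{f_i-f_i^0}_{C^{0,\alpha}}\le Cd^{2\alpha}.
\end{equation}
The annuli are disjoint, so these bounds also hold for the sums over $i$.

\emph{Step 3: the fixed point.} By Lemma \ref{lem:runge} there is $v_*$ with $Lv_*=0$ and $v_*(p)=1$. Subtracting a multiple of $v_*$ from the Dirichlet solution gives a right inverse $G$ of $L$ with $(Gf)(p)=0$. Put $\mathcal Q(v)=\cH(v)-H-Lv$ and
\[
\mathcal F(v)=G\Big(\sum_if_i-\zeta H-\mathcal Q(v)\Big).
\]
Each $f_i^0-\zeta H1_{Z_i}$ is bounded, has integral zero, and is supported in $B(p_i,10d)$. These balls have bounded overlap. By the Poincar\'e inequality, $\sum f_i^0-\zeta H$ is therefore $O(d)$ in $W^{-1,q}$, and it is $O(1)$ in $L^q$. Elliptic estimates and interpolation, with $q$ large, give
\[
\Big\lVert G\Big(\sum f_i^0-\zeta H\Big)\Big\rVert_{C^{1,\alpha}}\le Cd^{1/2}.
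\]
The divergence form \eqref{eq:div} and the Schauder estimate \cite[Theorem 8.33]{GT} give $\norm{G\mathcal Q(v)}_{C^{1,\alpha}}\le C\delta^2$. Since $\cH$ is quasilinear, we also have $\norm{\mathcal Q(v)}_{C^{0,\alpha}}\le C\delta d^{-2\alpha}$. With \eqref{eq:fi} we obtain
\[
\norm{\mathcal F(v)}_{C^{1,\alpha}}\le C(d^{1/2}+d^{2\alpha}+\delta^2),\qquad
\norm{\mathcal F(v)}_{C^{2,\alpha}}\le C(d^{-\alpha}+\delta d^{-2\alpha}).
\]
Choose first $\delta$ and then $d$ so small that $\mathcal F$ maps $\mathcal K$ into itself. By Lemma \ref{lem:neck}(4), $\mathcal F$ is continuous from $\mathcal K\subset C^2$ to $C^1$, and hence to $C^2$ by compactness. Schauder's fixed point theorem gives $v\in\mathcal K$ with
\[
\cH(v)=(1-\zeta)H+\sum_if_i,\qquad v(p)=0.
\]

Outside the discs $\{|x|<d\}$, the function $u=v+\sum\chi_d\psi_i$ now satisfies $\cH(u)=(1-\zeta)H$. Continue its graph into each disc by the immersion of Lemma \ref{lem:neck}, including the neck and the second sheet. Inside the discs $\cH(v)=(1-\zeta)H$. The resulting surface is therefore minimal, and hence smooth, except over a compact subset of $E$. Its boundary lies in $E$. For small $d$ the point $p$ lies in none of the discs or annuli, so the surface passes through $\iota(p)$. Cutting away the part that is not minimal completes the proof.
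\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}(b)]
Take $E=\tM\setminus M$, and suppose that $K\ne\emptyset$. Let $q$ be a maximum point of $\rho|_K$.

We may assume that $d\rho(q)\ne0$, by the following device from \cite{Wh}. If $d\rho(q)=0$, subtract a small multiple of the squared distance from $q$, making the maximum strict and the critical point nondegenerate. The Hessian has a positive direction, so there are points $q'\notin K$ arbitrarily near $q$. Translate $\rho$ in a chart so that its critical point moves to $q'$. The new function still satisfies (b) locally, and its restriction to $K$ has a local maximum at a regular point.

Take a small minimal disc tangent to $\Pi=\ker d\rho(q)$. The Hessian at $q$ of the restriction of $\rho$ to the disc is $\nabla^2\rho|_\Pi-(\p_\nu\rho)A$. Choose the trace-free form $A$ to make it positive definite. After shrinking the disc, we have $\rho>\rho(q)$ on its boundary, which therefore lies in $\Omega$. Proposition \ref{prop:complete} gives $q\in\Omega$, a contradiction. So $K=\emptyset$, and (c) applies.
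\end{proof}

\subsection{Reaching every point when $n\le6$}\label{sec:points}

We use the following results on a closed manifold of dimension $3\le n+1\le7$. The numbers $\omega_k(g)$ are the min-max widths.
\begin{enumerate}
\item[(i)] The Weyl law \cite{LMN}: $k^{-1/(n+1)}\omega_k(g)\to a(n)\Vol(g)^{n/(n+1)}$, with $a(n)>0$.
\item[(ii)] \cite[Lemmas 1 and 2]{MNS}: the widths are locally Lipschitz in $g\in C^0$. A smooth embedded path of $C^q$ metrics, $q\ge4$, has arbitrarily small smooth perturbations $g'_\lambda$ with the following property. For almost every $\lambda$ and every $k$, there are closed embedded $g'_\lambda$-minimal hypersurfaces $S_j$ of total index at most $k$, and positive integers $m_j$, such that
\[
\omega_k(g'_\lambda)=\sum m_j|S_j|,\qquad\p_\lambda\omega_k(g'_\lambda)=\sum\frac{m_j}2\int_{S_j}\tr_{S_j}\p_\lambda g'_\lambda .
\]
\item[(iii)] Compactness \cite{SS,Sh}: consider closed embedded minimal hypersurfaces of bounded area and index, for metrics converging in $C^q$. A subsequence converges, as varifolds and in Hausdorff distance, to a closed embedded minimal hypersurface with multiplicities.
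\end{enumerate}

\begin{Lemma}\label{lem:weyl}
Let $n\le6$. No closed embedded minimal hypersurface $S_0\subset K$ has a one-sided collar $S_0\times(0,s_0)$ contained in $\Omega$.
\end{Lemma}

\begin{proof}
Suppose otherwise, and write $g=ds^2+\gamma_s$ on the collar. Fix a nonzero $\vartheta\in C_c^\infty((0,1);[0,1])$. For small $t>0$ and $0\le\lambda\le1$, put
\[
g_\lambda=(1+\lambda\vartheta(s/t))^2ds^2+\gamma_s
\]
on the collar, and $g_\lambda=g$ elsewhere. Let $\sigma$ be the $g_\lambda$-distance from $S_0$ in the collar. The set $\{0<\sigma<2t\}$ contains the support of $\p_\lambda g_\lambda$. On this set $|\nabla^2\sigma|\le C$, and $|\Delta\sigma|\le Ct$ because $S_0$ is minimal.

Let $S$ be a closed connected embedded $g_\lambda$-minimal hypersurface that meets the collar. Since $g_\lambda=g$ near $K$, Proposition \ref{prop:complete} shows that $S$ is disjoint from $S_0$. We have $\Delta_S\sigma=\Delta\sigma-\nabla^2\sigma(\nu,\nu)$. Also $|\nabla^2\sigma(\nu,\nu)|\le C|\nabla^S\sigma|^2$, since $\nabla^2\sigma$ annihilates $\nabla\sigma$. Integration by parts on $S\cap\{0<\sigma<2t\}$ gives
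\[
\int|\nabla^S\sigma|^2=\int(2t-\sigma)\Delta_S\sigma\le Ct^2|S|+Ct\int|\nabla^S\sigma|^2 .
\]
For small $t$ we absorb the last term and obtain
\begin{equation}\label{eq:stress}
\frac12\int_S\tr_S\p_\lambda g_\lambda\le Ct^2|S| .
\end{equation}
This is trivially true if $S$ misses the collar.

Fix $k$, and let the perturbation in (ii) tend to zero. By (iii), the hypersurfaces $S_j$ satisfy \eqref{eq:stress} for the perturbed path with constant $Ct^2+o(1)$, uniformly in $\lambda$. Integrating in $\lambda$ gives $\omega_k(g_1)\le e^{Ct^2}\omega_k(g_0)$. By (i), $\Vol(g_1)\le(1+Ct^2)\Vol(g_0)$. But $\Vol(g_1)\ge\Vol(g_0)+ct$ with $c>0$, which is a contradiction for small $t$.
\end{proof}

It remains to find such a collar when $K\ne\emptyset$. We use standard facts on sets of finite perimeter, for which see \cite{Ma}.

\begin{Lemma}\label{lem:perimeter}
Let $n\le6$. There is $r_1>0$ such that
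\begin{equation}\label{eq:outward}
\Per(U\cap\Omega)\le\Per(U)
\end{equation}
for every set $U$ compactly contained in a ball $B$ of radius $r_1$. In particular, $\Omega$ has finite perimeter. Moreover, every open set that meets $K$ meets it in positive measure.
\end{Lemma}

\begin{proof}
Choose $r_1$ so small that the squared distance from the center is strictly convex on $B$, and that each point of $B$ lies on a minimal disc with boundary outside $B$. By approximation we may assume that $U$ is open and smooth.

Choose $0\le\vartheta_j\in C_c^\infty(\Omega\setminus\p U)$ increasing to $\infty$ at each point of $\Omega\setminus\p U$. Let $U_j$ minimize
\[
\Per(V)+\int_{V\triangle U}\vartheta_j\qquad\text{over }V\subset B .
\]
Intersecting with a smaller concentric ball that contains $\overline U$ does not increase this functional. We may therefore take $U_j\Subset B$. Since $n\le6$, we can regard $U_j$ as an open set with smooth boundary, minimal outside $\supp\vartheta_j$. There is no closed minimal hypersurface in $B$, so every component of $\p U_j$ meets $\Omega$. By Proposition \ref{prop:complete}, $\p U_j\subset\Omega$.

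If $q\in K\cap U_j$, take a minimal disc through $q$ with boundary outside $B$, and cut it off near $\p U_j$. The piece containing $q$ has boundary in $\Omega$, contrary to Proposition \ref{prop:complete}. Hence $\overline{U_j}\subset\Omega$.

Comparison with $U$ gives $\Per(U_j)+\int_{U_j\triangle U}\vartheta_j\le\Per(U)$. Thus $U_j\to U\cap\Omega$ in $L^1$, and \eqref{eq:outward} follows by lower semicontinuity.

Finally, let $q\in K$ and $B(q,s)\subset U$. Then $\Per(U_j)\le\Per(U_j\cup B(q,s))$. By the isoperimetric inequality, the positive function $m(s)=|B(q,s)\setminus U_j|$ satisfies $m'\ge cm^{n/(n+1)}$ almost everywhere. So $m(s)\ge cs^{n+1}$. Letting $j\to\infty$ gives $|K\cap B(q,s)|\ge cs^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}(a)]
Call a domain \emph{mean concave} if the mean curvature vector of its boundary points strictly outward. Change the metric in a ball away from $M$ so that this ball contains a mean concave domain $O$, for instance a spherical cap larger than a hemisphere. Take $E=O^{\rm int}$. By trimming and (c), it suffices to prove that $K=\emptyset$. Suppose not.

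Let $\Sigma$ be a minimal surface with boundary in $E$. It carries a function without critical points, and exponentiating a large multiple of it gives $\varphi>0$ with $J\varphi>0$. For small $s$, the immersed slab $\{|t|\le s\varphi\}$ lies in $\Omega$. Its two faces are mean concave, and its lateral boundary lies in $E$. The interiors of countably many such slabs cover $\Omega$. Let $C_j$ be the union of $O$ and the first $j$ slabs. Near each of its boundary points, $C_j$ is a finite union of smooth mean concave domains.

Let $G_j$ minimize perimeter among sets with $C_j\subset G\subset\Omega$, up to null sets. Then $\Per(G_j)\le\Per(\Omega)<\infty$. We claim that $G_j$ minimizes perimeter in small balls without any constraint. Let $G'$ agree with $G_j$ outside a compact subset of a small ball. If $T$ is one of the mean concave domains above, then $\Per(G'\cup T)\le\Per(G')$. This follows from the divergence theorem on $T\setminus G'$, applied to the outward unit gradient of the signed distance from $\p T$, which has negative divergence. Hence $\Per(G'\cup C_j)\le\Per(G')$. Next apply \eqref{eq:outward} to the part of $G'\cup C_j$ in the ball. We get
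\[
\Per(G_j)\le\Per((G'\cup C_j)\cap\Omega)\le\Per(G'\cup C_j)\le\Per(G'),
\]
which proves the claim.

Thus $\p G_j$ is a smooth closed embedded minimal hypersurface. By the maximum principle it is disjoint from $C_j$. All small inward variations therefore respect the constraints. Since first eigenfunctions have a sign, $\p G_j$ is stable. By (iii), a subsequence converges to a closed embedded minimal hypersurface $S$.

Since $G_j\to\Omega$ in $L^1$, the function $1_\Omega$ is almost everywhere constant on each component of $\tM\setminus S$. By the openness of $\Omega$ and the last part of Lemma \ref{lem:perimeter}, each component lies entirely in $\Omega$ or entirely in $K$, and both cases occur. As $\tM$ is connected, some component $S_0$ of $S$ has $K$ on one side and $\Omega$ on the other. Since $K$ is closed, $S_0\subset K$. This contradicts Lemma \ref{lem:weyl}.
\end{proof}

\section{Kernel of the minimal surface transform}\label{sec:kernel}

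Let $h$ be smooth and zero outside $M$. On an anchored sheet, let $I(u)$ be the integral of half the tangential trace of $h$ over the graph of $u$. Consider a minimal surface in Fermi coordinates, with a local orthonormal frame $e_i$. The variation of $\nu$ in the direction $v$ is $-\nabla v$. Hence $DI(0)v=\int_\Sigma mv$, where
\begin{equation}\label{eq:m}
m=\frac12\tr_\Sigma\nabla_\nu h-\sum_i(\nabla_{e_i}h)(\nu,e_i)-\langle h,A\rangle .
\end{equation}
If $\Sigma$ is admissible, define $w_\Sigma$ by $Jw_\Sigma=m$ and $w_\Sigma|_{\p\Sigma}=0$. It changes sign with $\nu$.

\begin{Lemma}\label{lem:local}
Suppose that $\cR h=0$ on all anchored minimal surfaces. Then $w_\Sigma(p)$, for $p$ in the interior of $\Sigma$, depends only on $(\iota(p),\nu(p))$.
\end{Lemma}

\begin{proof}
Arrange two tangent admissible anchored minimal surfaces as a normalized configuration. Let $w_\pm$ vanish on $\p\Sigma_\pm$ and satisfy $DI_\pm(0)U=\int w_\pm L_\pm U$ for all $U\in H_0^1$. Then $w_{\Sigma_\pm}=\langle\p_t\Phi_\pm,\nu\rangle w_\pm$. So $w_\pm(0)$ are the values of $w_{\Sigma_\pm}$ for opposite normals, and we must show that $w_+(0)+w_-(0)=0$.

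Glue the surfaces by Lemma \ref{lem:neck} with $b=0$ and $c_0=0$. Put $\varrho=\eps|\log\eps|$ and fix $x_0$ with $|x_0|=\varrho$. We remove the neck and fill in the two holes by setting
\[
u_\pm=(1-\chi_\varrho)\psi_\pm+\chi_\varrho\,\eps\phi_\pm(x_0/\eps).
\]
Then $u_\pm\to0$ in $C^1$, and the boundary values tend to zero in $C^{2,\alpha}$. The glued surface is minimal, and it differs from the union of the two graphs by pieces of area $O(\varrho^n)$. Hence
\begin{equation}\label{eq:sum}
I_+(u_+)+I_-(u_-)=O(\varrho^n)=o(\eps^{n-1}).
\end{equation}

We now drop the signs. By \eqref{eq:cat} and \eqref{eq:psi}, on $\varrho\le|x|\le2\varrho$ we have
\[
\psi-\eps\phi(x_0/\eps)=\eps^{n-1}\big(\Gamma-\Gamma(x_0)+o(\varrho^{2-n})\big)
\]
in the scale invariant $C^2$ norm. The function $f=\cH(u)$ is supported in $|x|\le2\varrho$, and there it equals $\Delta u+o(\eps^{n-1}\varrho^{-n})$. Therefore
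\[
|f|\le C\eps^{n-1}\varrho^{-n},\qquad\int f=\eps^{n-1}(1+o(1)).
\]
The embedding $L^q\subset H^{-1}$, with $q$ slightly larger than $2n/(n+2)$, gives $\norm f_{H^{-1}}^2=o(\eps^{n-1})$.

Let $u'$ be the small minimal graph with the same boundary value as $u$. Then $I(u')=0$ and $u'\to0$ in $C^{2,\alpha}$. The difference $U=u-u'$ solves $\big(\int_0^1D\cH(u'+sU)\,ds\big)U=f$. By \eqref{eq:div}, this operator converges to $L$ in the operator norm from $H_0^1$ to $H^{-1}$. Thus $\norm U_{H^1}^2=o(\eps^{n-1})$.

Define $w'$ in the same way as $w$, but linearizing at $u'$. Then $w'\to w$ in $C^1$. Both $I(u)$ and $\int w'\cH(u)$ are integrals of functions of the $1$-jet of $u$. Taylor's formula gives
\[
I(u)=\int w'\,D\cH(u')U+O(\norm U_{H^1}^2)=\int w'f+O(\norm U_{H^1}^2)=\eps^{n-1}(w(0)+o(1)).
\]
Inserting this in \eqref{eq:sum} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
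Suppose first that $h=\cL_Xg$, with $X=0$ outside $M$. The first variation formula gives $I(u)=-\int\langle\vec H,X\rangle$, where $\vec H$ is the mean curvature vector of the graph. Hence $\cR h=0$, and $w_\Sigma=-\langle X,\nu\rangle$.

Conversely, let $\cR h=0$. By ampleness and Lemma \ref{lem:local}, there is a function $W$ on the whole unit sphere bundle with $w_\Sigma=W(\iota,\nu)$. It is smooth by Lemma \ref{lem:runge}. Small discs show that it vanishes over $\tM\setminus M$.

Expand the equation $J(W(\iota,\nu))=m$ by the chain rule. Derivatives of $A$ occur only through $\Div A$, which is a Ricci curvature term by the Codazzi equation. At a fixed $(y,\nu)$, both sides are thus polynomials in $A$. By Lemma \ref{lem:runge} they agree on an open set of trace-free $A$, and so for all such $A$. Since $m$ is affine in $A$, the quadratic part of the left side vanishes:
\[
\tr\big((\nabla^2_{S^n}W+W\,\mathrm{Id})A^2\big)=0 .
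\]
Here the Hessian is taken on the unit sphere of $T_y\tM$. Averaging over rotations of $A$ gives $\Delta_{S^n}W+nW=0$ on the whole sphere. So $W$ is linear in $\nu$. That is, $W=-\langle X,\nu\rangle$ for a smooth field $X$ vanishing outside $M$.

Replace $h$ by $h-\cL_Xg$. Then $m=0$ for all $(y,\nu,A)$. By \eqref{eq:m}, the restriction of $h$ to each hyperplane is a multiple of $g$. Since $n\ge2$, this gives $h=\beta g$ for a function $\beta$. Now \eqref{eq:m} reads $\frac n2\p_\nu\beta=0$ for all $\nu$. Hence $\beta$ is constant, and so it is zero.
\end{proof}

\section{Stability for general deformations}\label{sec:stability}

Together with Theorem \ref{thm:ample}, the following result gives Theorem \ref{thm:main}. We write $F_j=F_{\Sigma_j}$.

\begin{Theorem}\label{thm:stability}
Let $n\ge2$ and let $(M,g^\circ)$ be smooth and ample. There are admissible anchored minimal surfaces $\Sigma_1,\dots,\Sigma_N$, balls $B_j$ in finite dimensional subspaces of $C^\infty(\p\Sigma_j)$, and constants $s,\eps,C>0$ with the following properties. Let $g_1,g_2$ be smooth metrics that agree outside $M$ and satisfy $\norm{g_i-g^\circ}_{C^s}\le\eps$.
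\begin{enumerate}
\item There is a smooth diffeomorphism $\Psi$, equal to the identity outside $M$, such that
\[
\norm{\Psi^*g_2-g_1}_{L^2}\le C\sum_j\norm{F_j(g_1)-F_j(g_2)}_{H^{n/2+1}(B_j)} .
\]
\item Given any $l\in\mathbb N$ and $\mu\in(0,1)$, one can choose $s,\eps,C$ and $\Psi$ so that also
\[
\norm{\Psi^*g_2-g_1}_{C^l}\le C\sum_j\norm{F_j(g_1)-F_j(g_2)}^\mu_{L^2(B_j)} .
\]
\item If $g_2$ is conformal to $g_1$, both estimates hold with $\Psi=\mathrm{id}$, and $H^{n/2+1}$ can be replaced by $H^{n/2}$.
\end{enumerate}
\end{Theorem}

Every $C^\infty$ neighborhood of $g^\circ$ contains the smooth metrics in some $C^s$ ball. It therefore suffices to work with $C^\infty$ neighborhoods.

\subsection{The Bolker condition and an elliptic estimate}

For each unit vector $(y,\nu)$ of $\tM$, choose an admissible anchored minimal surface $\Sigma$ and an interior point $p$ with $(\iota(p),\nu(p))=(y,\nu)$. If $y\notin M$, take a small disc disjoint from $M$. These discs are auxiliary, since their areas are the same for $g_1$ and $g_2$.

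Let $a\in C_c^\infty(\Sigma^{\rm int})$ equal $1$ near $p$ and near $\iota^{-1}(M)$. For a finite dimensional family $\Sigma_z$ of minimal graphs, let $V_z=\langle\p_z\iota_z,\nu_z\rangle$ be its vector of Jacobi fields. By Lemma \ref{lem:runge} and compactness, we can choose the family with two properties. First, \eqref{eq:jet} is a submersion at $(0,p)$. Second, $V_0$ does not vanish near $\supp a$, and $x\mapsto[V_0(x)]$ embeds a neighborhood of $\supp a$ into projective space. Both properties persist for $z$ near a small closed ball $\overline B$ and for $g$ near $g^\circ$.

Take $a'\in C_c^\infty(B)$ equal to $1$ near $0$. For tensors $h$ and functions $u$, put
\[
Rh(z)=\frac{a'(z)}2\int_{\Sigma_z}a\tr_{\Sigma_z}h,\qquad R^0u(z)=a'(z)\int_{\Sigma_z}au .
\]
If $h=0$ outside $M$, then $Rh=a'\,DF_\Sigma(g)h$. A partition of unity on $\Sigma$ shows that $R$ and $R^0$ are Fourier integral operators with canonical relation
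\[
\{(z,\tau V_z(x);\ \iota_z(x),\tau\nu_z(x)):\ \tau\ne0\}.
\]
The second property says that its left projection is an injective immersion, which is the Bolker condition.

The clean composition calculus (\cite{Gu}, \cite[Theorem 25.2.3]{Ho}) then gives the following. Let $\mathcal A$ have this canonical relation, and order $k$ less than that of $R^0$. Then $\mathcal A$ gains $n/2+k$ Sobolev derivatives, and $\mathcal A^*\langle D_z\rangle^{n+2k}\mathcal A$ is a pseudodifferential operator of order $0$. Its principal symbol at $(y,\xi)$ is the integral of $\sigma(\mathcal A)^*\sigma(\mathcal A)$ against a positive density on the fiber over $(y,\xi)$.

Let $\delta_g$ be the formal adjoint of $Y\mapsto\cL_Yg$.

\begin{Proposition}\label{prop:elliptic}
There are finitely many of these families such that, uniformly for $g$ near $g^\circ$,
\begin{equation}\label{eq:elliptic}
\norm h_{L^2}\le C\Big(\sum_j\norm{R_jh}_{H^{n/2+1}}+\norm{\delta_gh}_{H^{-1}}+\norm h_{H^{-1}}\Big).
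\end{equation}
If $\delta_gh$ and all $R_jh$ are smooth, then so is $h$.
\end{Proposition}

\begin{proof}
The principal symbol of $R$ sees only $\tr_{\xi^\perp}h$, so we separate this part. Let $Q$ be a classical pseudodifferential operator of order $0$ with principal symbol $h\mapsto\frac12\tr_{\xi^\perp}h$. Then $T=R-R^0Q$ has order one less than $R^0$. Where $aa'\ne0$, write $\sigma(T)=\sigma(R^0)\theta$.

Let $h_0$ be a trace-free tensor at $y$ with $h_0(\nu,\cdot)=0$. We claim that on the fiber over $(y,\nu)$, near $(z,x)=(0,p)$,
\begin{equation}\label{eq:symbol}
\theta h_0=\frac i2\langle h_0,A_z(x)\rangle+\text{const}.
\end{equation}
This statement is microlocal, so we may assume that $a$ is supported near $p$. Choose $\varphi$ with $\nabla\varphi(y)=\nu$ whose restriction to $\Sigma$ has a nondegenerate critical point at $p$. Extend $h_0$ to a trace-free field supported near $y$ with $h_0(\nabla\varphi,\cdot)=0$. Then $Q(e^{i\lambda\varphi}h_0)$ has an asymptotic expansion with leading term $\lambda^{-1}e^{i\lambda\varphi}q_1$, for some function $q_1$ on $\tM$. On $\Sigma_z$ we have
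\[
\tr_{\Sigma_z}h_0=-h_0(\nu_z,\nu_z)=-(\p_{\nu_z}\varphi)^{-2}h_0(\nabla^{\Sigma_z}\varphi,\nabla^{\Sigma_z}\varphi).
\]
One integration by parts turns $R(e^{i\lambda\varphi}h_0)$ into $\lambda^{-1}\int_{\Sigma_z}e^{i\lambda\varphi}q_2$, where $q_2=-\frac i2\langle h_0,\nabla^2\varphi-A_z\rangle$ at the critical point. Comparing the leading stationary phase terms for $T$ and $R^0$ gives $\theta h_0=q_2-q_1$ at that point. This proves \eqref{eq:symbol}.

Let $\Lambda=(1-\Delta_g)^{1/2}$ and $\mathcal A(u,h)=R^0\Lambda^{-1}u+Th$. Consider the following system of order $0$:
\begin{equation}\label{eq:system}
(u,h)\mapsto\big(\mathcal A^*\langle D_z\rangle^{n+2}\mathcal A(u,h),\ \ \Lambda^{-1}\delta_gh,\ \ Qh-\Lambda^{-1}u\big).
\end{equation}
Suppose that its principal symbol at $(y,\nu)$ annihilates $(u_0,h_0)$. The last two components give $h_0(\nu,\cdot)=0$ and $\tr h_0=0$. The first gives $u_0+\theta h_0=0$ on the fiber near $(0,p)$. Since \eqref{eq:jet} is a submersion, $A_z$ ranges there over an open set of trace-free forms. By \eqref{eq:symbol}, $h_0=0$, and then $u_0=0$.

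By compactness, finitely many families give a combined system whose principal symbol is everywhere injective. The phases and amplitudes depend continuously on $g$ in $C^\infty$, and hence so does the full symbol of the system. The elliptic estimate, with remainder $\norm{(u,h)}_{H^{-2}}$, is therefore uniform near $g^\circ$.

Apply it with $u=\Lambda Qh$. Then $\mathcal A(u,h)=Rh$, the last component of \eqref{eq:system} vanishes, and $\norm u_{H^{-2}}\le C\norm h_{H^{-1}}$. This gives \eqref{eq:elliptic}. Elliptic regularity gives the last assertion.
\end{proof}

\subsection{The linearized problem in a fixed gauge}

Fix a nonzero $0\le\zeta\in C_c^\infty(\tM\setminus M)$. The operator $Y\mapsto\delta_g\cL_Yg+\zeta Y$ is elliptic and self-adjoint. It is invertible, because a Killing field that vanishes on an open set is zero. Let $\mathcal E$ be an extension operator from $\tM\setminus M$ that is bounded on all Sobolev spaces of nonnegative order. For a tensor $k$, define $Y$ and $X_g(k)$ by
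\[
\delta_g\cL_Yg+\zeta Y=\delta_gk,\qquad X_g(k)=Y-\mathcal E(Y|_{\tM\setminus M}).
\]
The operator $X_g$ gains one derivative, and $X_g(k)=0$ outside $M$. Moreover,
\begin{equation}\label{eq:proj}
X_g(\cL_Zg)=Z\qquad\text{if }Z=0\text{ outside }M.
\end{equation}

\begin{Proposition}\label{prop:linear}
After adding finitely many families, the following holds uniformly for $g$ near $g^\circ$. If $k\in L^2$ vanishes outside $M$ and $X_g(k)=0$, then
\[
\norm k_{L^2}\le C\sum_j\norm{R_jk}_{H^{n/2+1}}.
\]
For $k=\beta g$ the estimate holds with $H^{n/2}$, and without the condition $X_g(k)=0$.
\end{Proposition}

\begin{proof}
Let $\vartheta$ be a cutoff equal to $1$ near $M$. Choose its support so close to $M$ that $a=1$ on its preimage in all our surfaces. Put $h=k-\cL_{\vartheta Y}g$, so that $R_jh=R_jk$. By pseudolocality, $(1-\vartheta)Y$ and $\zeta Y$ are obtained from $k$ by smoothing operators. The same is then true of $\delta_gh=\zeta Y+\delta_g\cL_{(1-\vartheta)Y}g$. Also $\norm Y_{L^2}\le C\norm k_{H^{-1}}$. Thus \eqref{eq:elliptic} gives
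\begin{equation}\label{eq:semi}
\norm{k-\cL_Yg}_{L^2}\le C\Big(\sum_j\norm{R_jk}_{H^{n/2+1}}+\norm k_{H^{-1}}\Big).
\end{equation}
Since $k=0$ outside $M$, Korn's inequality bounds $\norm Y_{H^1(\tM\setminus M)}$ by the right side of \eqref{eq:semi}. The condition $X_g(k)=0$ says that $Y=\mathcal E(Y|_{\tM\setminus M})$. Hence $\norm Y_{H^1}$, and therefore $\norm k_{L^2}$, is also bounded by the right side of \eqref{eq:semi}.

For $g=g^\circ$, the space $\mathcal N$ of those $k$ as above for which all $R_jk$ vanish is consequently finite dimensional. Its elements are smooth. Indeed, $k-\cL_Yg$ is smooth by Proposition \ref{prop:elliptic}, so $\cL_Yg$ is smooth up to the boundary in $\tM\setminus M$. So is $Y$, because $\nabla^2Y$ is a linear expression in $\nabla\cL_Yg$ and $Y$. It follows that $Y=\mathcal E(Y|_{\tM\setminus M})$ and $k$ are smooth on $\tM$.

By Theorem \ref{thm:kernel} and \eqref{eq:proj}, each nonzero $k\in\mathcal N$ satisfies $\cR k(\Sigma)\ne0$ for some anchored minimal surface, which we may take admissible. Adding a family of the above type through $\Sigma$ lowers $\dim\mathcal N$. After finitely many additions, $\mathcal N=0$.

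If the estimate failed on every neighborhood of $g^\circ$, there would be $g_i\to g^\circ$ in $C^\infty$ and corresponding tensors $k_i$ with $\norm{k_i}_{L^2}=1$ whose transforms tend to zero. A subsequence converges weakly in $L^2$ and strongly in $H^{-1}$ to an element of $\mathcal N$. The bound obtained from \eqref{eq:semi} shows that this limit is nonzero, which is a contradiction.

For $k=\beta g$ we have $Rk=\frac n2R^0\beta$, and $\sum_j(R_j^0)^*\langle D_z\rangle^nR_j^0$ is elliptic. The same argument applies once we know that $\cR(\beta g^\circ)=0$ forces $\beta=0$ for smooth $\beta$ vanishing outside $M$. By Theorem \ref{thm:kernel}, $\beta g^\circ=\cL_Xg^\circ$. Then $X$ is a conformal Killing field that vanishes on an open set, so $X=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stability}}

By the implicit function theorem and Schauder estimates, there is $l_0$ such that each $F_j$ is a $C^2$ map from a $C^{l_0}$ neighborhood of $g^\circ$ to $C^{n+1}(\overline{B_j})$, with bounded second derivative. Fix an integer $\sigma>2l_0+n+1$.

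On the space of $H^{\sigma+1}$ vector fields vanishing outside $M$, consider the $C^1$ map
\[
Z\mapsto X_{g_1}\big((\exp Z)^*g_2-g_1\big),
\]
where $\exp$ is the exponential map of $g^\circ$. For $g_1=g_2=g^\circ$ it vanishes at $0$, and its derivative there is the identity by \eqref{eq:proj}. For $g_1,g_2$ near $g^\circ$ it therefore has a small zero $Z$.

Put $\Psi=\exp Z$ and $k=\Psi^*g_2-g_1$. Then $k=0$ outside $M$ and $X_{g_1}(k)=0$. By shrinking the neighborhood we can make $\norm k_{H^\sigma}$ as small as we like. The map $\Psi$ takes small $\Psi^*g_2$-minimal graphs to small $g_2$-minimal graphs with the same boundary, so $F_j(g_1+k)=F_j(g_2)$. Proposition \ref{prop:linear} and Taylor's formula give
\[
\norm k_{L^2}\le C\sum_j\norm{F_j(g_2)-F_j(g_1)}_{H^{n/2+1}(B_j)}+C\norm k_{C^{l_0}}^2 .
\]
By interpolation, $\norm k_{C^{l_0}}^2\le C\norm k_{L^2}\norm k_{H^\sigma}$. The last term can thus be absorbed, which gives the estimate in (1).

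For (2), take $\sigma$ so large that $\norm k_{C^l}\le C\norm k_{L^2}^{\sqrt\mu}$ whenever $\norm k_{H^\sigma}\le1$. On a small enough neighborhood, the functions $F_j(g_i)$ are bounded in any given Sobolev norm. Hence the $H^{n/2+1}$ norm of their difference is at most a constant times its $L^2$ norm to the power $\sqrt\mu$. Combining these bounds with (1) gives (2).

It remains to make $\Psi$ smooth. If the data agree, then $\Psi$ is an isometry between smooth metrics, so it is smooth. Otherwise, approximate $Z$ in $H^{\sigma+1}$ by smooth fields supported in $M$, and double the constants.

For (3), run the same argument with $k=g_2-g_1$, using the last part of Proposition \ref{prop:linear}. \qed

\begin{Remark}\label{rem:final}
Suppose that ampleness holds with embedded surfaces, as in \cite{BLST}. Then the families in Proposition \ref{prop:elliptic} can be taken embedded, and immersed surfaces serve only to remove a finite dimensional kernel. If in addition $g^\circ$ is analytic, \cite[Theorem 1.5]{BLST} removes the kernel in the conformal case using embedded surfaces. Part (3) then holds with embedded surfaces only.

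The exponent $n/2+1$ in \eqref{eq:elliptic} cannot be lowered. The tensors $h=e^{i\lambda\varphi}h_0$ used in its proof have constant $L^2$ norm, while $h$ and $\delta_gh$ are $O(\lambda^{-1})$ in $H^{-1}$. The decomposition $R=R^0Q+T$ shows that $\norm{R_jh}_{H^\gamma}=O(\lambda^{\gamma-n/2-1})$.
\end{Remark}

\appendix

\section{Gluing a catenoidal neck}\label{sec:neck}

We prove Lemma \ref{lem:neck}.

\subsection*{The approximate solution}

Put $\eta=1-\chi_{r_*\eps}$ and $\psi_\pm^\circ=\chi_{r_0/2}(\eps\phi_\pm(x/\eps)\mp c_0)$. On the two ends of $\Sigma_\eps$ define
\[
\Phi_\eps(x,t)=\Phi_\pm\big(x,\ \psi^\circ_\pm\mp(1-\eta)v_\pm+t\big).
\]
Where $\eta=0$, the map $\Phi_\eps(\cdot,0)$ parametrizes $\eps\cC$ translated vertically by $-c_0$. Extend $\Phi_\eps$ over the core using a transversal field on $\cC$ that equals $\pm\p_t$ on the ends. Extend the density by rescaling a fixed density on $\cC$. Let $\cH_\eps$ be the corresponding operator \eqref{eq:div}.

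We claim that
\begin{equation}\label{eq:error}
\norm{\cH_\eps(\eta b)-\eta\cH_\pm(b)}_{0,-1/2}\le C\kappa .
\end{equation}
On $r\le2r_*\eps$, translate and dilate by $1/\eps$. The graph of $\eta b$ then differs from $\cC$ by $O(\Theta\eps)$, and the metric differs from $g(0)$ by $O(\eps|\log\eps|)$. Both terms in \eqref{eq:error} are therefore $O(\Theta|\log\eps|)$ on this region.

On $r\ge2r_*\eps$ the error is $\cH_\pm(b+\psi^\circ)-\cH_\pm(b)$. Let $a^{jk}(x,u,du)$ be the principal coefficients of $\cH_\pm$. For $r\le r_0/2$ we have $a^{jk}(0,0,d\psi^\circ)\p_{jk}\psi^\circ=0$, as well as
\[
|\psi^\circ|\le C\eps|\log\eps|,\qquad|\p^k\psi^\circ|\le C\eps r^{-k}\quad(k\ge1).
\]
The terms containing $\p^2\psi^\circ$ are thus $O((\Theta r+\eps|\log\eps|)\eps r^{-2})$. The other terms are $O(\Theta(\eps|\log\eps|+\eps/r))$. For $r\ge r_0/2$ the error is $O(\Theta\eps|\log\eps|)$. Altogether the error is $O(\Theta|\log\eps|\,\eps/r)$, also in the rescaled H\"older norm. This proves \eqref{eq:error}.

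\subsection*{The model operators}

We need right inverses that are bounded from $\norm\cdot_{0,-1/2}$ to $\norm\cdot_{2,3/2}$.

On $\Sigma_\pm$, solve the Dirichlet problem $L_\pm u=f$. Since $f=O(r^{-1/2})$, the usual bounds on the Green function give $|du(x)-du(0)|\le C|x|^{1/2}$. By Lemma \ref{lem:runge}, we can subtract a solution of $L_\pm v=0$ that has the same $1$-jet at $0$ and depends linearly on this jet. Rescaled Schauder estimates show that this defines a bounded right inverse $G_\pm$.

On the Euclidean catenoid, the linearized operator $L_0$ equals $J$ up to multiplication on both sides by positive functions tending to $1$ at infinity. It is asymptotic to the Laplacian on both ends. Since $3/2$ is not an integer, $L_0$ is Fredholm between the weighted spaces. It is surjective provided that no nonzero Jacobi field is $O(r^{1/2-n})$; see \cite{LM,FP}.

To check this, separate variables. The modes of degree $0$ and $1$ are spanned by the fields coming from translations, rotations and dilation. No nonzero combination of these decays faster than $r^{1-n}$ on both ends. For a mode of degree at least $2$, divide its profile by the profile of a horizontal translation, which is positive and comparable to $r^{1-n}$. The quotient tends to zero at both ends and obeys the maximum principle, so it vanishes. Hence $L_0$ has a bounded right inverse $G_0$. We fix it by requiring $L^2$-orthogonality to the kernel on the core.

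\subsection*{The exact solution}

First consider the normalized configuration with $c_0=0$. Use cutoffs at $r\sim\eps^{1/2}$ to write $f=f_0+f_++f_-$. Here $f_0$ is supported in $r\le2\eps^{1/2}$, and $f_\pm$ is supported in $\Sigma_\pm\cap\{r\ge\eps^{1/2}\}$.

Choose logarithmic cutoffs $\beta_0,\beta_\pm$ equal to $1$ on these three sets. We require that $\beta_0$ be supported in $r\le\eps^{1/4}$, that $\beta_\pm$ be supported in $\Sigma_\pm\cap\{r\ge\eps^{3/4}\}$, and that $r^k|\p^k\beta|\le C/|\log\eps|$ for $1\le k\le3$. With $G_0$ rescaled to $\eps\cC$, put
\[
G_\eps f=\beta_0G_0f_0+\beta_+G_+f_++\beta_-G_-f_- .
\]
This operator is bounded uniformly in $\eps$. The commutators with the cutoffs have norm $O(1/|\log\eps|)$. On the support of each cutoff, $D\cH_\eps(0)$ differs from the corresponding model by $o(1)$ in operator norm. Hence $D\cH_\eps(0)G_\eps=\mathrm{Id}+o(1)$.

After rescaling by $1/r$ near any point, the coefficients of $\cH_\eps$ are uniformly smooth. They change by a uniformly small amount if we perturb the configuration slightly or include $c_0$. A function $u$ becomes $u/r$ under this rescaling, with $C^{2,\alpha}$ norm at most $Cr^{1/2}\norm u_{2,3/2}$. Consequently, with the same $G_\eps$,
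\[
\norm{D\cH_\eps(u)G_\eps-\mathrm{Id}}\le\tfrac12
\]
for all nearby configurations, provided that $\eps$ and $\norm u_{2,3/2}$ are small. By \eqref{eq:error}, if $c$ is small, the map
\[
f\mapsto f-\cH_\eps(\eta b+G_\eps f)+\eta\cH_\pm(b)
\]
is a contraction of a ball of radius $C\kappa$. Let $f$ be its fixed point and put $e=G_\eps f$. The graph of $\eta b+e$ has properties (1)--(3).

For (4), note that each model inverse is continuous on bounded sets for locally uniform convergence, because the conditions defining it pass to limits. Suppose that the configurations converge and the functions $b$ converge in $C^2$. The fixed points are bounded in $C^{0,\alpha}(\Sigma_\eps)$. Every uniform subsequential limit of them is a fixed point of the limiting contraction, and so it is uniquely determined. Hence the functions $e$ converge in $C^2$. \qed

\end{document}
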